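# Non-reduced algebras with trivial cotangent complex in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhatt asked whether an algebra over a field of characteristic zero whose cotangent complex vanishes must be ind-étale. We show that the answer is no, and that a $\mathbb Q$-algebra embeds in one with vanishing cotangent complex if and only if it is integral over $\mathbb Q$. More generally, every nil ideal in a $\mathbb Q$-algebra can be enlarged to a flat idempotent nil ideal for which the cotangent complex is almost zero, in the sense of almost ring theory. We also construct a non-reduced example that is free over $\mathbb Z$.

## 1. Introduction

All rings are commutative. An ideal is *nil* if all its elements are nilpotent. We write $L_{A/k}$ for the cotangent complex, $L_A=L_{A/\mathbb Q}$, and $\mathrm{AQ}_n(A)=H_n(L_A)$.

An ind-étale algebra $A$ over a field $k$ is reduced and satisfies $L_{A/k}\simeq0$. Bhatt asked about the converse.

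> **Question** ([Bh, Question 0.3]; also [Mo, Question C.3], [MS, §4], [MM, §1]). Let $k$ be a field of characteristic zero. Is there a $k$-algebra $A$ with $L_{A/k}\simeq 0$ that is not ind-étale?

### Previous results

* In characteristic $p$ there is a non-reduced algebra with trivial cotangent complex. It is due to Gabber and relies on Frobenius [Bh, Proposition 0.2].
* In characteristic zero, Gabber constructed a non-reduced algebra with $\Omega_{A/k}=H_0(L_{A/k})=0$. His construction embeds any finite-dimensional local $k$-algebra with residue field $k$ in such an algebra [MS, Theorem 2.2, Lemma 2.5]. It does not control higher homology.
* In characteristic zero, Mukhopadhyay and Smith proved that $\Omega_{A/k}=0$ forces $A$ to be reduced if $A$ is noetherian, or local and adically separated, or $\mathbb N$-graded with $A_0$ noetherian [MS, §3].
* Mondal and Mukhopadhyay proved that, in characteristic zero, $\Omega_{A/k}=0$ forces $A$ to be integral over $k$, and hence ind-étale if it is reduced [MM]. They left the non-reduced case open.

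To my knowledge, it was not even known whether a formally étale $\mathbb Q$-algebra can be non-reduced.

### New results

**Theorem A.** *Let $A$ be a $\mathbb Q$-algebra and $I\subset A$ a nil ideal. There are a ring extension $A\subset B$, split as a map of $A$-modules, and a nil ideal $\mathfrak n\subset B$ containing $I$, such that:*

1. *$A/I\to B/\mathfrak n$ is an isomorphism;*
2. *$\mathfrak n=\mathfrak n^2$, and $\mathfrak n$ is flat over $B$;*
3. *$L_B\to L_{B/\mathfrak n}=L_{A/I}$ is a quasi-isomorphism.*

Taking $A=\mathbb Q[\varepsilon]$ with $\varepsilon^2=0$ and $I=(\varepsilon)$ gives a non-reduced local algebra $B$ with $L_B\simeq0$. After base change, this answers the Question over every field of characteristic zero.

**Theorem B.** *Let $k$ be a field of characteristic zero.*

1. *If $k$ is algebraic over $\mathbb Q$, then a $k$-algebra embeds in a $k$-algebra $B$ with $L_{B/k}\simeq0$ if and only if it is integral over $k$.*
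2. *If $k$ is not algebraic over $\mathbb Q$, then some finite-dimensional $k$-algebra embeds in no formally étale $k$-algebra.*

**Theorem C.** *There is a ring $B$, free as an abelian group, such that for every nonzero ring $k$ the algebra $B_k=k\otimes_{\mathbb Z}B$ is non-reduced and satisfies $L_{B_k/k}\simeq0$.*

The proof of Theorem C, in §7, is explicit and independent of the rest of the paper. It gives a second answer to the Question.

### Method

We use the central idea of Gabber and Ramero [GR]. A flat idempotent ideal separates homological algebra into an "almost" part and a part modulo the ideal, and the cotangent complex respects this separation.

Artinian local rings have no nonzero proper idempotent ideals. However, their maximal ideals become flat and idempotent along a tower of split extensions. We therefore sheafify $\mathrm{AQ}_n$ for the topology of split extensions. Almost ring theory shows that the resulting sheaves have an additivity property (§§2–3). We classify all sheaves with this property (§4), and an Ext computation then forces ours to vanish (§5).

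We use the standard properties of the cotangent complex [Il]: transitivity, flat base change, and compatibility with localisation and filtered colimits. Unadorned tensor products are over $\mathbb Q$.

## 2. Almost excision

We need two results of Gabber and Ramero, in the following special cases.

**(GR1)** [GR, Theorem 2.4.23]. If $T\to T'$ is a surjection of rings with $\mathrm{Tor}_i^T(T',T')=0$ for all $i>0$, then $L_{T'/T}\simeq0$.

**(GR2)** [GR, Proposition 4.1.4]. Let $\mathfrak a=\mathfrak a^2$ be a flat ideal of $R$. If $R\to S$ is a ring map whose kernel and cokernel are killed by $\mathfrak a$, then the homology of $L_{S/R}$ is killed by $\mathfrak a$.

They give the following analogue of Wodzicki's excision theorem [Wo].

**Lemma 2.1.** *Let $R=\mathbb Q\oplus\mathfrak a$, where $\mathfrak a$ is a flat idempotent ideal. Suppose that $R\to S$ maps $\mathfrak a$ isomorphically onto an ideal of $S$. Then $\mathfrak a$ is flat over $S$, and the maps*
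$$L_R\to L_S\to L_{S/\mathfrak a}$$
*form part of a distinguished triangle.*

*Proof.* The kernel and cokernel of $R\to S$ are killed by $\mathfrak a$. The exact functor $\mathfrak a\otimes_R-$ annihilates such modules, because $\mathfrak a=\mathfrak a^2$. Hence multiplication $\mathfrak a\otimes_RS\to\mathfrak a$ is an isomorphism, and $\mathfrak a$ is flat over $S$.

Let $T$ be $R$ or $S$. Then $\mathfrak a\otimes^{\mathbf L}_TT/\mathfrak a=\mathfrak a/\mathfrak a^2=0$, so (GR1) applies to $T\to T/\mathfrak a$. By transitivity, $L_{T/\mathfrak a}\simeq T/\mathfrak a\otimes^{\mathbf L}_TL_T$. This gives a triangle
$$\mathfrak a\otimes_TL_T\to L_T\to L_{T/\mathfrak a}.$$
For $T=R$ it says that $\mathfrak a\otimes_RL_R\simeq L_R$.

By (GR2), $\mathfrak a\otimes_SL_{S/R}\simeq0$. Transitivity for $\mathbb Q\to R\to S$ then gives $\mathfrak a\otimes_RL_R\simeq\mathfrak a\otimes_SL_S$. So the triangle for $T=S$ is the required one. ∎

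## 3. The split topology

Let $\mathrm{Art}$ be a small skeleton of the category of finite-dimensional local $\mathbb Q$-algebras with residue field $\mathbb Q$. Write $U=\mathbb Q\oplus\mathfrak m_U$.

An injection $U\to V$ in $\mathrm{Art}$ is a **cover** if $V=U\oplus N$ for some $U$-submodule $N\subset\mathfrak m_V$. Covers are stable under composition and under pushout along any map $U\to U'$. So they define a Grothendieck topology on $\mathrm{Art}^{\mathrm{op}}$.

A *presheaf* is a covariant functor $F$ from $\mathrm{Art}$ to $\mathbb Q$-vector spaces. We write $x_*$ for $F(x)$. It is a *sheaf* if
$$F(U)\to F(V)\rightrightarrows F(V\otimes_UV)$$
is an equaliser for every cover. Sheafification $F\mapsto F^\#$ is exact. Every section of $F^\#$ comes from $F$ on some cover, and a section of $F$ vanishes in $F^\#$ exactly when it vanishes on some cover.

Let $\mathfrak m$ denote the presheaf $U\mapsto\mathfrak m_U$.

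**Lemma 3.1.** *The presheaf $\mathfrak m$ is a sheaf, and $H^i(U,\mathfrak m)=0$ for all $U$ and all $i>0$.*

*Proof.* For a cover, a $U$-linear retraction $V\to U$ contracts the complex
$$0\to U\to V\to V\otimes_UV\to\cdots.$$
The augmented Čech complex of $\mathfrak m$ is a direct summand of this complex, so it is exact. Vanishing of higher Čech cohomology for all covers implies vanishing of higher cohomology [St, Tag 03F9]. ∎

### Rees covers

Given $U\in\mathrm{Art}$, choose $N\ge1$ with $\mathfrak m_U^N=0$. Put $\mathfrak m_U^n=U$ for $n\le0$, and define
$$U^\dagger=\Big(\bigoplus_{n\in\mathbb Z}\mathfrak m_U^nt^n\Big)\Big/(t^{-N}).$$
Its part of degree $n$ is $\mathfrak m_U^n/\mathfrak m_U^{n+N}$. This is $U$ for $n=0$ and is zero for $|n|\ge N$. Homogeneous elements of nonzero degree are therefore nilpotent. So $U^\dagger\in\mathrm{Art}$, and $U\to U^\dagger$ is a cover.

**Lemma 3.2.** *Let $R=\mathbb Q\oplus\mathfrak a$ with $\mathfrak a$ a nil ideal. Suppose that every finite subset of $R$ lies in a finite-dimensional subalgebra $U$ whose inclusion extends to a map $U^\dagger\to R$. Then $\mathfrak a$ is flat and idempotent.*

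*Proof.* Every $a\in\mathfrak m_U$ factors in $U^\dagger$ as $a=(at)\cdot t^{-1}$, with both factors nilpotent. So $\mathfrak a=\mathfrak a^2$.

Suppose that $\sum r_ia_i=0$ with $r_i\in R$ and $a_i\in\mathfrak a$, and choose $U$ containing these elements. Let $b_i$ and $c$ be the images in $\mathfrak a$ of $a_it$ and $t^{-1}$. Then $a_i=b_ic$ and $\sum r_ib_i=0$. This verifies the equational criterion for flatness. ∎

### Additivity

Two maps $x,y:U\to V$ in $\mathrm{Art}$ are **orthogonal** if $x(\mathfrak m_U)\,y(\mathfrak m_U)=0$. In that case there is a ring map $x\boxplus y:U\to V$ given on $\mathfrak m_U$ by $u\mapsto x(u)+y(u)$.

A sheaf is **additive** if $(x\boxplus y)_*=x_*+y_*$ for all orthogonal pairs. The sheaf $\mathfrak m$ is additive, and so is every subsheaf of an additive sheaf. An additive sheaf has $F(\mathbb Q)=0$, as one sees by taking $x=y=\mathrm{id}_{\mathbb Q}$.

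**Proposition 3.3.** *The sheaves $\mathrm{AQ}_n^\#$ are additive.*

*Proof.* Put $W_U=U\times_{\mathbb Q}U=\mathbb Q\oplus\mathfrak m_U\oplus\mathfrak m_U$. The two inclusions $i_1,i_2:U\to W_U$ form the universal orthogonal pair. So we must show that
$$\delta=(i_1\boxplus i_2)_*-i_{1*}-i_{2*}$$
vanishes on $\mathrm{AQ}_n^\#(U)$. If $U\to V$ is a cover, then so is $W_U\to W_V$. It therefore suffices to show that, for every $U$ and every $z\in\mathrm{AQ}_n(U)$, the class $\delta(z)$ vanishes on a cover of $W_U$.

Let $U_0=U$, $U_{j+1}=U_j^\dagger$ and $R=\varinjlim U_j$. By Lemma 3.2, the maximal ideal of $R$ is flat and idempotent. Let
$$S=R\times_{\mathbb Q}R=\varinjlim W_{U_j},$$
with projections $p_1,p_2$ to $R$. By Lemma 2.1, the sequence
$$\mathrm{AQ}_n(R)\xrightarrow{i_{1*}}\mathrm{AQ}_n(S)\xrightarrow{p_{2*}}\mathrm{AQ}_n(R)$$
is exact. Since $p_1i_1=\mathrm{id}$, the map $(p_{1*},p_{2*})$ is injective on $\mathrm{AQ}_n(S)$.

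Both projections kill the image of $\delta(z)$, because $p_1i_2$ and $p_2i_1$ factor through $\mathbb Q$. So $\delta(z)$ vanishes in $\mathrm{AQ}_n(S)$, and hence in some $\mathrm{AQ}_n(W_{U_j})$. ∎

## 4. Classification of additive sheaves

Let $F$ be an additive sheaf and put $D=\mathbb Q[\varepsilon]$. For $\theta\in F(D)$ and $a\in V$ with $a^2=0$, let $\theta(a)\in F(V)$ be the image of $\theta$ under $\varepsilon\mapsto a$. Additivity gives
$$\theta(a+b)=\theta(a)+\theta(b)\qquad\text{if }a^2=ab=b^2=0.\tag{1}$$
In particular, $\theta(\lambda a)=\lambda\theta(a)$ for $\lambda\in\mathbb Q$.

**Lemma 4.1.** *Let $0\ne s\in\mathfrak m_U$ with $s\,\mathfrak m_U=0$. If $z\in F(U)$ maps to zero in $F(U/s)$, then $z=\theta(s)$ for some $\theta\in F(D)$.*

*Proof.* Choose a vector space complement $N$ to $\mathbb Qs$ in $\mathfrak m_U$. This complement shows that the map $D\to U$, $\varepsilon\mapsto s$, is a cover. By the sheaf condition, it suffices to prove that $x_*z=x'_*z$ for the two maps $x,x':U\to V=U\otimes_DU$.

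The element $a=x(s)=x'(s)$ is killed by $\mathfrak m_V$. Put
$$V'=(\mathbb Q\oplus\mathfrak m_V\oplus\mathfrak m_U)\,/\,\mathbb Q\cdot(0,a,s),$$
where the product of the summands $\mathfrak m_V$ and $\mathfrak m_U$ is zero. Then $V\to V'$ is a cover, with complement $N$.

Let $y:U\to V'$ be given by the last summand. It is orthogonal to both $x$ and $x'$, and $y(s)=-a$. So $x\boxplus y$ and $x'\boxplus y$ factor through $U/s$, and therefore kill $z$. By additivity,
$$x_*z=-y_*z=x'_*z\quad\text{in }F(V').$$
Since $F(V)\to F(V')$ is injective, the lemma follows. ∎

**Lemma 4.2.** *If $a_1,\dots,a_r\in V$ satisfy $a_i^2=0$ and $\sum a_i=0$, then $\sum\theta(a_i)=0$ for every $\theta\in F(D)$.*

*Proof.* It suffices to treat the universal case
$$U=\mathbb Q[e_1,\dots,e_r]\big/\big(e_1^2,\dots,e_r^2,\textstyle\sum e_i\big),\qquad z=\sum\theta(e_i).$$
Grade $U$ by $\deg e_i=1$, and let $\sigma$ be the automorphism that multiplies degree $j$ by $2^j$. By (1), $\sigma_*z=2z$, and $z$ vanishes in $F(U/\mathfrak m_U^2)$.

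Choose a chain of homogeneous ideals from $\mathfrak m_U^2$ down to $0$ with one-dimensional quotients. Let $J'\supset J$ be consecutive terms, and suppose that $z$ vanishes in $F(U/J')$. The line $J'/J$ is spanned by a homogeneous element $s$ of some degree $j\ge2$, and $s$ is killed by $\mathfrak m_U$.

By Lemma 4.1, the image $\bar z\in F(U/J)$ equals $\theta'(s)$ for some $\theta'\in F(D)$. Then
$$2\bar z=\sigma_*\bar z=\theta'(2^js)=2^j\bar z,$$
so $\bar z=0$. Induction along the chain gives $z=0$. ∎

**Proposition 4.3.** *Every additive sheaf $F$ is isomorphic to $F(D)\otimes\mathfrak m$.*

*Proof.* Let $G(V)\subset\mathfrak m_V$ be the span of the elements of square zero. By Lemma 4.2, the rule $\theta\otimes\sum a_i\mapsto\sum\theta(a_i)$ defines a map of presheaves $F(D)\otimes G\to F$.

We claim that $G^\#=\mathfrak m$. The map
$$\mathbb Q[t]/(t^{r+1})\to\mathbb Q[e_1,\dots,e_r]/(e_1^2,\dots,e_r^2),\qquad t\mapsto\textstyle\sum e_i,$$
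is the inclusion of the invariants of the symmetric group. Averaging shows that it is a cover. (This substitution also appears in Gabber's construction [MS, Lemma 2.5].) Pushing it out shows that every $a\in\mathfrak m_V$ becomes a sum of square-zero elements on a cover. This proves the claim.

We obtain a map of sheaves $\phi:F(D)\otimes\mathfrak m\to F$ that is an isomorphism on $D$.

We prove that $\phi$ is surjective on each $U$ by induction on $\dim U$. The case $U=\mathbb Q$ holds because $F(\mathbb Q)=0$. Otherwise, let $z\in F(U)$ and choose $s$ as in Lemma 4.1. By induction and the surjectivity of $\mathfrak m_U\to\mathfrak m_{U/s}$, we can subtract an element of the image of $\phi$ so that $z$ vanishes in $F(U/s)$. Then $z=\theta(s)=\phi(\theta\otimes s)$ for some $\theta$.

Finally, $K=\ker\phi$ is an additive sheaf with $K(D)=0$. The surjectivity just proved, applied to $K$, gives $K=0$. ∎

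## 5. The cotangent complex vanishes locally

For a presheaf, or a nonnegatively graded chain complex of presheaves, $P$, we write $\mathrm{RHom}(P,\mathfrak m)$ for $\mathrm{RHom}(P^\#,\mathfrak m)$, computed in sheaves of $\mathbb Q$-vector spaces. We use the same convention for Ext.

**Lemma 5.1.** *Let $j\ge1$. Then $\mathrm{Hom}(\mathfrak m^{\otimes j},\mathfrak m)$ is one-dimensional, spanned by multiplication, and $\mathrm{Ext}^i(\mathfrak m^{\otimes j},\mathfrak m)=0$ for $i>0$.*

*Proof.* We follow Breen's method [Br] of approximating a sheaf by the chains on an Eilenberg–MacLane object.

*Step 1: acyclic objects.* Let $E$ be a finite-dimensional vector space. The set-valued functor $U\mapsto\mathfrak m_U\otimes E$ is the increasing union of the functors $\mathrm{Hom}(U_N,-)$, where $U_N=\mathrm{Sym}(E^\vee)/\mathrm{Sym}^{>N}$. Let $\mathbb Q[\mathfrak m\otimes E]$ be the free presheaf of vector spaces on this functor. By Lemma 3.1 and the surjectivity of the transition maps,
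$$\mathrm{RHom}(\mathbb Q[\mathfrak m\otimes E],\mathfrak m)=R\varprojlim_N\mathfrak m_{U_N}=\prod_{d\ge1}\mathrm{Sym}^dE^\vee.\tag{2}$$
This is concentrated in degree zero and is natural in $E$.

For a pointed set $X$, put $\widetilde{\mathbb Q}[X]=\mathbb Q[X]/\mathbb Q[*]$. The presheaf $\bigotimes_{l=1}^j\widetilde{\mathbb Q}[\mathfrak m\otimes E_l]$ is a direct summand of $\mathbb Q[\mathfrak m\otimes\bigoplus_l E_l]$. Under (2), it corresponds to the power series that vanish whenever one of the $j$ groups of variables is set to zero. Hence
$$\mathrm{RHom}\Big(\bigotimes_{l}\widetilde{\mathbb Q}[\mathfrak m\otimes E_l],\mathfrak m\Big)=\prod_{d_1,\dots,d_j\ge1}\ \bigotimes_l\mathrm{Sym}^{d_l}E_l^\vee.\tag{3}$$

*Step 2: approximation.* Fix $q\ge2$. Let $E_\bullet$ be the simplicial vector space whose normalised complex is $\mathbb Q$ in degree $q$. It is finite-dimensional in each degree. Let $P$ be the chain complex of presheaves $\widetilde{\mathbb Q}[\mathfrak m\otimes E_\bullet]$. Evaluating formal sums gives a map
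$$P\to\mathfrak m\otimes E_\bullet\simeq\mathfrak m[q].$$

The simplicial set $\mathfrak m_U\otimes E_\bullet$ is a $K(\mathfrak m_U,q)$. Below degree $2q$, its reduced rational homology consists only of $\mathfrak m_U$ in degree $q$, and evaluation is an isomorphism on this group. By the Künneth formula, the fibre of $P^{\otimes j}\to\mathfrak m^{\otimes j}[jq]$ has homology only in degrees $\ge(j+1)q$. Therefore
$$\mathrm{Ext}^i(\mathfrak m^{\otimes j},\mathfrak m)=H^{jq+i}\,\mathrm{RHom}(P^{\otimes j},\mathfrak m)\qquad(0\le i<q).$$

*Step 3: computation.* By (3), $\mathrm{RHom}(P^{\otimes j},\mathfrak m)$ is the product, over $d_1,\dots,d_j\ge1$, of the cochain complexes $\bigotimes_l\mathrm{Sym}^{d_l}(E_\bullet^\vee)$.

Now $\mathrm{Sym}^d(E^\vee_\bullet)$ is a direct summand of $(E_\bullet^\vee)^{\otimes d}$. By the Eilenberg–Zilber theorem, it has cohomology only in degree $dq$. Below degree $(j+1)q$, the only contribution therefore comes from $d_1=\dots=d_j=1$, and it is $\mathbb Q$ in degree $jq$.

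Since $q$ is arbitrary and multiplication is a nonzero map, the lemma follows. ∎

For $n\ge1$, put $C_n(U)=U\otimes\mathfrak m_U^{\otimes n}$, and put $C_n=0$ for $n\le0$. The Hochschild differential is
$$b(u_0\otimes\dots\otimes u_{n+1})=\sum_{i=0}^{n}(-1)^iu_0\otimes\dots\otimes u_iu_{i+1}\otimes\dots\otimes u_{n+1}+(-1)^{n+1}u_{n+1}u_0\otimes u_1\otimes\dots\otimes u_n.$$
Thus $C$ is the positive-degree part of the normalised Hochschild complex. The omitted differential from degree $1$ to degree $0$ is zero because $U$ is commutative.

We use the Hodge decomposition of Hochschild homology in characteristic zero [Lo, §§4.2, 4.5], in the following form.

**(H)** The complex of presheaves $C$ has a direct summand $\Lambda$, the image of the first Eulerian idempotent, with natural isomorphisms $H_{n+1}(\Lambda(U))\cong\mathrm{AQ}_n(U)$ for $n\ge0$.

**Lemma 5.2.** $\mathrm{RHom}(C,\mathfrak m)\simeq0$.

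*Proof.* We have $C_n=\mathfrak m^{\otimes n}\oplus\mathfrak m^{\otimes(n+1)}$. By Lemma 5.1, $\mathrm{RHom}(C,\mathfrak m)$ is the complex $\mathrm{Hom}(C,\mathfrak m)$. In degree $n\ge1$ it has the basis
$$\alpha_n(u_0\otimes\dots\otimes u_n)=u_0u_1\cdots u_n,\qquad\beta_n(u_0\otimes\dots\otimes u_n)=\bar u_0\,u_1\cdots u_n,$$
where $\bar u_0\in\mathbb Q$ is the residue of $u_0$. The formula for $b$ gives
$$\alpha_nb=\sum_{i=0}^{n+1}(-1)^i\alpha_{n+1},\qquad\beta_nb=\sum_{i=1}^{n}(-1)^i\beta_{n+1}.$$
So the differential leaving degree $n$ is bijective for odd $n$ and zero for even $n$. The complex starts in degree $1$, so it is acyclic. ∎

**Theorem 5.3.** *For every $U\in\mathrm{Art}$ and $n\ge0$, every class in $\mathrm{AQ}_n(U)$ vanishes on some cover of $U$.*

*Proof.* Suppose not, and let $n$ be minimal with $F=\mathrm{AQ}_n^\#\ne0$. By (H), $F$ is the lowest nonzero homology sheaf of $\Lambda^\#$. Hence
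$$\mathrm{Hom}(F,\mathfrak m)=H^{n+1}\mathrm{RHom}(\Lambda,\mathfrak m),$$
and this is zero by Lemma 5.2. But by Propositions 3.3 and 4.3, $F$ is a nonzero direct sum of copies of $\mathfrak m$. This is a contradiction. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem A.* We may assume $A\ne0$. We construct rings $A=B_0\subset B_1\subset\cdots$ with compatible surjections onto $A/I$ whose kernels $J_i$ are nil.

Given $B_i$, consider the set of all pairs consisting of a cover $U\to V$ in $\mathrm{Art}$ and a map $U\to B_i$ sending $\mathfrak m_U$ into $J_i$. Let $B_{i+1}$ be the tensor product over $B_i$ of all the algebras $B_i\otimes_UV$.

Each factor has the form $B_i\oplus(B_i\otimes_UN)$ with $N\subset\mathfrak m_V$. So $B_{i+1}=B_i\oplus N_i$ as $B_i$-modules, where $N_i$ lies in the ideal generated by all the $\mathfrak m_V$. The surjection $B_i\to A/I$ extends to $B_{i+1}$ by sending each $\mathfrak m_V$ to zero. Its kernel $J_{i+1}=J_i\oplus N_i$ is nil.

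Put $B=\bigcup B_i$ and $\mathfrak n=\bigcup J_i$. Then $A\to B$ splits, $\mathfrak n$ is nil, and assertion 1 holds.

The ring $R=\mathbb Q\oplus\mathfrak n$ is the filtered union of its finite-dimensional subalgebras $U$. By construction, each inclusion $U\to R$ extends along every cover of $U$. Lemma 3.2 shows that $\mathfrak n$ is idempotent and flat over $R$. Theorem 5.3 shows that
$$\mathrm{AQ}_n(R)=\varinjlim\mathrm{AQ}_n(U)=0\quad\text{for all }n.$$
Lemma 2.1, applied to $R\to B$, now gives assertions 2 and 3. ∎

*Proof of Theorem B.* (1) Let $A$ be integral over $k$, and hence over $\mathbb Q$. Let $I$ be its nilradical. Then $A/I$ is a filtered union of finite products of number fields, so $L_{A/I}\simeq0$. Theorem A gives $A\subset B$ with $L_B\simeq0$. Since $L_{k/\mathbb Q}\simeq0$, we also have $L_{B/k}\simeq0$.

The converse is in [MM]; we recall the argument. If $b\in B$ is transcendental over $k$, then the nonzero ring $B\otimes_{k[b]}k(b)$ has a residue field. This is also a residue field of $B$, and it is transcendental over $k$. It therefore has nonzero differentials, so $\Omega_{B/k}\ne0$.

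(2) Choose $\lambda\in k$ transcendental over $\mathbb Q$ and a derivation $\partial$ of $k$ with $\partial\lambda=1$. By Theorem 5.3 for $n=0$, there is a cover $\mathbb Q[\varepsilon]\to U$, $\varepsilon\mapsto s$, with $ds=0$ in $\Omega_{U/\mathbb Q}$. Put
$$A=(k\otimes U)\otimes_{k[\varepsilon]}(k\otimes U),$$
where $\varepsilon$ maps to $\lambda s$ in the first factor and to $s$ in the second. Let $s_1,s_2\in A$ be the two images of $s$. Then $s_2=\lambda s_1$. Also $s_1\ne0$, because the second structure map splits.

Suppose that $A\subset B$ with $B$ formally étale over $k$. Make $B[\eta]/(\eta^2)$ a $k$-algebra by $c\mapsto c+(\partial c)\eta$. Lifting the identity of $B$ to this algebra extends $\partial$ to a derivation of $B$. This derivation kills $s_1$ and $s_2$, since each is the image of $s$ under a $\mathbb Q$-algebra map $U\to B$. Thus
$$0=\partial s_2=\partial(\lambda s_1)=s_1,$$
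a contradiction. ∎

## 7. An explicit construction over the integers

The construction counts the points of a non-square grid by rows and by columns. It is inspired by Greechie's orthomodular lattices without states [Gr], and by the fact, familiar in proof complexity, that small partial matchings cannot detect the pigeonhole principle.

A *nil monoid* is a commutative monoid $M$ with an absorbing element $0\ne1$ in which every $m\ne1$ has a power equal to $0$. Let $\mathbb Z[M]$ be its ordinary monoid ring. The basis element $[0]$ is idempotent, so
$$\mathbb Z[M]=\mathbb Z\times\mathbb Z_0[M],$$
where $\mathbb Z_0[M]=\mathbb Z[M]/([0])$ has basis $M\setminus\{0\}$.

**Proposition 7.1.** *Every finite nil monoid $M$ admits an injective homomorphism $\iota:M\to M'$, preserving $0$, to a finite nil monoid such that*
$$\iota_*:H_n(L_{\mathbb Z[M]/\mathbb Z})\to H_n(L_{\mathbb Z[M']/\mathbb Z})$$
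*is zero for all $n$.*

*Proof.* Choose $N$ so that every product of $N$ elements of $M\setminus\{1\}$ is $0$. Let $G$ be a grid with $r=2N+2$ rows and $r+1$ columns. A *line* is a row or a column. For $m\in M$ and $S\subset G$, let $m^S\in M^G$ be the function equal to $m$ on $S$ and to $1$ elsewhere.

Let $M'$ be the quotient of the product monoid $M^G$ by the congruence generated by
$$m^{R\setminus\{g\}}\sim m^{C\setminus\{g\}},\qquad 0^{\{g\}}\sim0^G,\tag{4}$$
for all $m\in M$ and $g\in G$, where $R$ and $C$ are the row and column through $g$.

Define homomorphisms $\phi_g,\psi_g:M\to M'$ by $\phi_g(m)=m^{\{g\}}$ and $\psi_g(m)=m^{R\setminus\{g\}}=m^{C\setminus\{g\}}$. By (4), the class of $m^\ell$ is the same for all lines $\ell$. Call it $\iota(m)$.

*The map $\iota$ is injective.* A *matching* is a subset of $G$ with no two points on one line. Since $r=2N+2$, a matching with at most $N+1$ points can be enlarged, one point at a time, to meet any $N+1$ given lines.

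A *screen* for $f\in M^G$ is a set of at most $N+1$ lines whose union contains the support $\{g:f(g)\ne1\}$. Fix $m\ne0$. Say that $f$ *represents* $m$ if it has a screen $\Sigma$ such that
$$\prod_{g\in\pi}f(g)=m\quad\text{for every matching $\pi$ meeting all lines of }\Sigma.\tag{5}$$
Such an $f$ has three properties.

(a) *Condition (5) holds for every screen $\Sigma'$ of $f$.* Take a matching meeting all lines of $\Sigma'$. Discard its points outside those lines, and then enlarge it to meet all lines of $\Sigma$. The discarded points and the added points all lie outside the lines of $\Sigma'$, so the product does not change.

(b) *The function $f$ never takes the value $0$.* Indeed, any point lies in a matching as in (5).

(c) *The support of $f$ is covered by $N-1$ lines.* The support contains no matching of size $N$, since enlarging one would give product $0$ in (5). The claim follows from König's theorem on bipartite matchings.

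We now show that representing $m$ is invariant under the congruence. By (b), the second relation in (4) never applies. For the first, let $f$ and $f'$ be $h\cdot n^{R\setminus\{g\}}$ and $h\cdot n^{C\setminus\{g\}}$ in either order, and suppose that $f$ represents $m$.

The lines from (c), together with $R$ and $C$, form a screen for both $f$ and $f'$. A matching that meets $R$ and $C$ either contains $g$, or has exactly one point in each of $R\setminus\{g\}$ and $C\setminus\{g\}$. In both cases $f$ and $f'$ have the same product over it. By (a), $f'$ represents $m$.

The function $m^R$ represents $m$. So $\iota(m')=\iota(m)$ implies that $(m')^R$ represents $m$, and (a) gives $m'=m$. Thus $\iota$ is injective. In particular $0\ne1$ in $M'$, and the second relation in (4) shows that $M'$ is nil.

*The map $\iota_*$ is zero.* Let $F_\bullet(M)\to M$ be the standard functorial simplicial resolution by free commutative monoids, with augmentation $x\mapsto\bar x$. Then $\mathbb Z[F_\bullet(M)]$ is a polynomial resolution of $\mathbb Z[M]$, so it computes the cotangent complex. The same holds for $M'$.

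For each line $\ell$, the pointwise product
$$\Phi_\ell=\prod_{g\in\ell}F_\bullet(\phi_g):F_\bullet(M)\to F_\bullet(M')$$
is a map of simplicial monoids lifting $\iota$. So the induced map of cotangent complexes gives $\iota_*$ on homology. By the Leibniz rule, this map is
$$dx\longmapsto\sum_{g\in\ell}\psi_g(\bar x)\;d\big(F_\bullet(\phi_g)(x)\big).$$
Each summand depends only on $g$, and not on the line $\ell$ through $g$. The sum of these maps over all rows therefore equals their sum over all columns. Hence $r\,\iota_*=(r+1)\,\iota_*$, and $\iota_*=0$. ∎

*Proof of Theorem C.* Start with $M_0=\{1,\varepsilon,0\}$, where $\varepsilon^2=0$. Put $M_{i+1}=M_i'$ and $M_\infty=\bigcup M_i$. By Proposition 7.1, $L_{\mathbb Z[M_\infty]/\mathbb Z}\simeq0$. The same holds for the direct factor $B=\mathbb Z_0[M_\infty]$.

The ring $B$ is free over $\mathbb Z$, so flat base change gives $L_{B_k/k}\simeq0$ for every ring $k$. If $k\ne0$, the basis element $\varepsilon$ is a nonzero element of $B_k$ with square zero. ∎
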